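\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Remark}{Remark}[section]
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Almost Universally Optimal Distributed Minimum Spanning Tree\\ and Partwise Aggregation with Constant Memory per Port}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elkin and Goldenfeld showed that a network can compute its minimum spanning tree (MST) in $\tilde O(D+\sqrt n)$ rounds with $\tilde O(m)$ messages and polylogarithmic memory. This time is optimal only on the worst networks. On a given network $G$ the right benchmark is the shortcut quality $\SQ(G)$, which can be exponentially smaller. When the topology is unknown, the best bound in terms of this parameter was $\mathrm{poly}(\SQ(G))\cdot n^{o(1)}$, even with unlimited memory. We give a randomized algorithm that computes an MST of every network in $\SQ(G)\cdot n^{o(1)}$ rounds with $m^{1+o(1)}$ messages, using \emph{a constant number of bits per port}. The vertices are anonymous and the messages have constant size. Thus, on every bounded-degree network, identical finite automata are almost as fast as unrestricted processors that know the topology. The same bounds hold for partwise aggregation. A variant with the same memory takes $\tilde O(D+\sqrt n)$ rounds and $\tilde O(m)$ messages.
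\end{abstract}

\section{Introduction}

\subsection{Background and Main Results}

Let $G$ be a network with $n$ vertices, $m$ edges and unweighted diameter $D$. Work on the distributed MST problem has optimized one resource after another. The algorithm of Gallager et al.\ \cite{GHS} sends $\tilde O(m)$ messages, and $\Omega(m)$ are necessary \cite{KPPRT}. Garay et al.\ \cite{GKP} and Kutten and Peleg \cite{KP} brought the time down to $\tilde O(D+\sqrt n)$, which is tight in the worst case \cite{PR}. Both bounds were attained together in \cite{PRS,Elkin,HHW}. Recently Elkin and Goldenfeld \cite{EG} attained them deterministically with $O(\log^2 n)$ bits per vertex.

Many networks admit much faster algorithms, and Garay et al.\ asked for one that is \emph{universally optimal}, that is, as fast as possible on each network. Haeupler, Wajc and Zuzic \cite{HWZ} identified the benchmark. Every MST algorithm needs $\tilde\Omega(\SQ(G))$ rounds on $G$ for some edge weights, where $\SQ(G)$ is the shortcut quality (Section~\ref{sec:sq}).\footnote{The bound is stated for algorithms that also announce the weight of the tree. Ours can announce it, bit by bit, at no extra asymptotic cost.} This parameter is always $O(D+\sqrt n)$. It is $\tilde O(D)$ on planar networks \cite{GH} and polylogarithmic on expanders.

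The lower bound is matched in \cite{HWZ} when all vertices know the topology in advance. Without this knowledge, Haeupler, R\"acke and Ghaffari \cite{HRG} achieve $\mathrm{poly}(\SQ(G))\cdot n^{o(1)}$ rounds. Shortcuts also appear to be expensive in memory: as \cite{EG} points out, a vertex stores routing information for every shortcut that passes through it. We are led to the following question.

\medskip\noindent\textbf{Open problem:} \textit{Can vertices with very little memory compute an MST of every network in nearly the time that this network requires, and with nearly the minimum number of messages?}\medskip

We show that they can, up to subpolynomial factors in time and messages. Our algorithm takes $\SQ(G)\cdot 2^{O(\sqrt{\log n\log\log n})}$ rounds and sends $m\cdot 2^{O(\sqrt{\log n\log\log n})}$ messages. A vertex $v$ uses $O(\deg v)$ bits in total, \emph{including its message buffers}. Up to a constant factor, this is the space needed to hold one bit from each neighbor. To our knowledge the time bound is new even for unlimited memory. A second algorithm has the same memory and the worst-case bounds of \cite{EG}, up to polylogarithmic factors. Both also solve the minimum spanning forest (MSF) and partwise aggregation (PWA) problems. The precise statement is Theorem~\ref{thm:main}.

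\begin{table}[h]
\centering\small
\caption{Distributed MST algorithms. A dash means that no bound is quoted. Per-vertex memory is counted as in \cite{EG}, without port buffers.}
\begin{tabular}{lllll}
\toprule
Reference & Time & Messages & Memory & Computation\\
\midrule
\cite{GHS} & $\tilde O(n)$ & $\tilde O(m)$ & $O(\log n)$ per vertex & Deterministic\\
\cite{Elkin} & $\tilde O(D+\sqrt n)$ & $\tilde O(m)$ & $\tilde O(\sqrt n)$ per vertex & Deterministic\\
\cite{EG} & $\tilde O(D+\sqrt n)$ & $\tilde O(m)$ & $O(\log^2 n)$ per vertex & Deterministic\\
\cite{HWZ} & $\tilde O(\SQ)$ & -- & Topology known & Randomized\\
\cite{HRG} & $\mathrm{poly}(\SQ)\,n^{o(1)}$ & -- & -- & Randomized\\
\textbf{This paper} & $\SQ\cdot n^{o(1)}$ & $m^{1+o(1)}$ & $O(1)$ per port & Randomized\\
\textbf{This paper} & $\tilde O(D+\sqrt n)$ & $\tilde O(m)$ & $O(1)$ per port & Randomized\\
\bottomrule
\end{tabular}
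\end{table}

In the model of \cite{EG}, where buffers retain their contents and are not charged, our algorithms use $O(\log n)$ bits per vertex (Remark~\ref{rem:eg}). Unlike the algorithm of \cite{EG}, they are randomized. We do not know how to make the $n^{o(1)}$ overhead polylogarithmic. As far as we know, that is open even for expanders with unlimited memory, where the best time is $2^{O(\sqrt{\log n})}$ \cite{GL}.

\subsection{Related Work}

\subsubsection{Memory Complexity}
Ben Basat et al.\ \cite{BCC} study CONGEST under memory limits, and Korman et al.\ \cite{KKM} give a self-stabilizing MST algorithm with logarithmic memory and linear time. Networks of finite automata go back at least to Rosenstiehl et al.\ \cite{RFH}. Itkis and Levin \cite{IL} build spanning trees with constant space per edge. The closest finite-state result is by Emek, Gil and Harlev \cite{EGH}. They compute an MST in polylogarithmic time when the hardware can send a beep across any connected subgraph in one round. We implement such beeps on forests by ordinary messages, and then follow their bit-serial version of Bor\r{u}vka's algorithm.

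\subsubsection{Additional Related Work}
Low-congestion shortcuts are due to Ghaffari and Haeupler \cite{GH}. Emdin et al.\ \cite{EGP} recently obtained universal optimality for a different problem, the broadcast of many packets.

Our routing procedure uses ideas from the theory of length-constrained expanders \cite{HRG,HHS,HHT}. The idea of building flow emulators one length scale at a time is from Haeupler et al.\ \cite{HHLRS}, who work in the sequential and parallel settings. Recursing on the digits of an address is from Ghaffari, Kuhn and Su \cite{GKS}. Our mixing procedure is a cut-matching game \cite{KRV} with an entropy potential \cite{KKOV,HHG}. Shrinking a graph by contraction and sparsification follows Spielman and Teng \cite{ST}. We prove the versions that we need, because we must control their memory.

\subsection{Technical Overview}

A finite automaton cannot store an identifier, a counter or a route. We therefore group automata into \emph{machines}, which are paths of about $z=n^{o(1)}$ automata that act as Turing machines with $z$ bits of tape. This slows everything down by a factor of $z^{O(1)}$. Three difficulties remain.

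First, a machine may have about $z$ neighbors, so it still cannot store a word for each of them. We find a subgraph that preserves routing up to a factor $z^{O(1)}$, and in which each machine is responsible for only $\tilde O(\sqrt z)$ edges. Each of these edges can then be given $\tilde\Omega(\sqrt z)$ bits.

Second, finding low-congestion paths with $h$ edges by the methods we use costs $\mathrm{poly}(h)$ time and memory, and $h$ may be as large as $\SQ(G)$. We only ever search for paths with $O(\lambda)$ edges, where $\lambda=n^{o(1)}$. The paths found become the edges of a virtual graph in which all routes are shorter by a factor of almost $\lambda$, and we repeat. A virtual edge is stored only at its ends, as a short list of edges of the previous graph. Intermediate machines keep no record of the routes that cross them, and random delays keep their queues short.

Third, a machine's clock is spread over several vertices, so merely waiting costs messages. Idle machines must stop their clocks. A machine that is woken recovers the time from the gap between a fast and a slow signal, as in the classical firing squad constructions \cite{Minsky}.

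A single procedure, \textsc{Mix}, performs the sparsification, the shortening and the final routing. It adds a few matchings of short paths to a set of terminals. Afterwards, any two nearby terminals either are well connected through these matchings or are separated by a small fractional cut.

\subsection{Structure of the Paper}
Section~\ref{sec:prelim} contains definitions. Section~\ref{sec:machines} builds the machines. Section~\ref{sec:mix} describes \textsc{Mix}, and Section~\ref{sec:route} uses it for routing. Section~\ref{sec:mst} constructs the MST. Appendix~\ref{app:sim} analyzes the simulation of machines, and Appendix~\ref{app:sub} analyzes the two subroutines of \textsc{Mix}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Computational Model}
The network $G$ is connected. Rounds are synchronous, and all vertices start together. Vertices have numbered ports and private coins, but no identifiers. A message has $O(1)$ bits. A vertex $v$ has $O(\deg v)$ bits of memory, including its buffers and its output. Its transition rule depends only on $\deg v$.

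A port cannot store a weight, so weights are presented serially. They are $b$-bit integers, not necessarily distinct, where $\log n\le b=O(\log n)$. In round $t$, both ports of an edge see bit $t\bmod b$ of its weight. Whenever $b$ divides $t$, every vertex sees a \emph{tick}. The vertices know nothing else. The output is one bit per port, indicating whether its edge is in the tree.

Wherever our algorithms need $\log n$, they use $b$. We assume that $n$ is sufficiently large. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for a constant $c$ as large as we wish. We take union bounds over polynomially many such events without comment.

\subsection{The Partwise Aggregation Problem}
A subgraph of $G$ is marked at the ports, and its connected components are called \emph{parts}. Each vertex holds an element of a fixed finite commutative monoid, and must learn the sum of the elements in its part. Longer values are treated in Remark~\ref{rem:words}. In the MSF problem we must find an MST of every part.

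\subsection{Shortcut Quality}\label{sec:sq}
Let $P_1,\dots,P_k$ be a partition of $V(G)$ into connected sets. A \emph{shortcut} assigns an edge set $E_i$ to each $P_i$. It has quality $c+d$ if every edge lies in at most $c$ sets $E_i$, and any two vertices of $P_i$ are within distance $d$ in $G[P_i]\cup E_i$. The parameter $\SQ=\SQ(G)$ is the least value such that every such partition has a shortcut of at most this quality. Taking one part shows that $\SQ\ge D$.

The \emph{length} of a family of walks is the largest number of edges in one of them. Its \emph{congestion} is the largest total number of visits to a node, ignoring walks with no edges. Its \emph{edge congestion} is the largest total number of traversals of an edge.

\begin{Claim}\label{c:forest}
Suppose that a family of walks in a forest $F\subseteq G$ has edge congestion at most two. Then their ends can be joined by walks in $G$ of length $O(\SQ\log n)$ and edge congestion $O(\SQ)$.
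\end{Claim}
\begin{proof}
Replace each walk by the path with the same ends, and take a heavy-path decomposition of $F$. Each path splits into $O(\log n)$ light edges and nontrivial subpaths of heavy paths. A vertex has at most two heavy edges, so it lies on at most four of these subpaths. Since they are intervals, the subpaths can be split into four classes, each consisting of vertex-disjoint paths. A class, completed by singletons, is a partition into connected sets. Replace each subpath by a shortest path in its shortcut, and keep the light edges.
\end{proof}

\subsection{Machine Networks}\label{sec:mn}
Most of our algorithm is described in an intermediate model. A \emph{machine network} is a connected graph $K$ with $M\le n^{O(1)}$ nodes, called machines, and maximum degree at most $\Delta\le n$. Machines have distinct $O(\log n)$-bit identifiers. A \emph{leader} is the root of a spanning tree of depth $D_K$.

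Each machine has a state of $z$ bits. In a round, an \emph{awake} machine may read its neighbors' states from the previous round, one at a time and repeatedly. It computes a new state in space $O(z)$ and time $z^{O(1)}$, and it may \emph{ring}. A machine is awake in a round exactly when it or a neighbor rang in the previous round. Initially only the leader is awake. Sleeping machines do not count rounds. The \emph{work} is the number of rings.

A broadcast or convergecast on the tree takes $O(D_K)$ rounds and $O(M)$ work. The leader uses them to start every operation and to compute global sums.

\begin{Claim}\label{c:deliver}
Suppose that packets must follow a family $\mathcal P$ of walks in $K$, with known bounds $L$ on the length and $C$ on the congestion. Suppose that a machine can determine the next hop of any packet that it holds. The packets can be delivered in $O(D_K+L+C)$ rounds with work $O(M+L+C+\sum_{P\in\mathcal P}(C+|P|))$. W.h.p., no machine ever holds more than $O(\log n)$ packets in transit.
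\end{Claim}
\begin{proof}
We use random delays \cite{LMR}. The leader broadcasts a start signal. After the signal reaches its source, each packet waits for an independent uniform number of rounds in $[1,C]$, and then makes one hop per round. A machine rings while it holds a waiting or moving packet. The leader counts rounds until all packets must have arrived. For a given machine and round, the number of moving packets is a sum of independent indicators with mean at most one, so Chernoff's bound applies.
\end{proof}

A packet may also choose its walk as it goes, using coins that are independent of the delays.

An \emph{overlay} is a graph $H$ whose nodes are hosted by machines, and whose edges have \emph{routes}, which are walks in $K$ between the hosts. We build an overlay $H'$ \emph{over} $H$ by storing each of its edges, at both ends, as a walk in $H$. A packet that crosses an edge of $H'$ pushes this walk on a stack in its header, and crosses its edges recursively. Lengths multiply under this composition, and so do congestions, up to a factor of two. In a \emph{step} of $H$, every node sends a message over each of its edges, using Claim~\ref{c:deliver}.

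Throughout, $\lambda=2^{\lceil\sqrt{\log n\log\log n}\rceil}$, so that
\begin{equation}\label{eq:lambda}
(\log n)^{O(\log n/\log\lambda)}=\lambda^{O(1)}.
\end{equation}
We write $O^*(x)$ for a quantity bounded by $x\cdot(\lambda\Delta)^{O(1)}$.

\section{Building Machines from Finite Automata}\label{sec:machines}

\subsection{Cells}
A vertex $v$ simulates $2^g$ \emph{cells}, where $\deg v\le 2^g<2\deg v$. They form a de Bruijn graph: cell $i$ is adjacent to cells $2i$ and $2i+1$ modulo $2^g$. In particular, they contain a binary tree rooted at cell $0$, in which the parent of $i$ is $\lfloor i/2\rfloor$. The first $\deg v$ cells represent the ports, and the two ports of an edge are adjacent.

The resulting \emph{cell network} has $\Theta(m)$ nodes, maximum degree five and diameter $O(D\log n)$. Every cell is a finite automaton that reads the states of its neighbors. A port sends a message only when its state changes. It therefore suffices to bound the total number of state changes, which we call the \emph{work} of the cells.

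\begin{Remark}\label{rem:eg}
In the model of \cite{EG}, vertices have identifiers and each port buffer retains its last message. Let the two ends of an edge take turns, in the order of their identifiers, and repeat what they receive. The two buffers then act as a shared register, which can be updated in $O(1)$ rounds and messages. Store the states of at most two cells per port in these registers. Apart from the buffers, a vertex needs only $O(\log n)$ bits, to scan its ports and to count rounds modulo $b$.
\end{Remark}

Consider a tree of cells. Each direction of each edge defines a \emph{slot}, located in the cell that it leaves. Following the edges of every cell in cyclic order arranges the slots in a cycle, the \emph{tour} of the tree. A slot has its own $O(1)$ bits. A tree with a marked root can thus run a Turing machine whose tape is its tour, with $O(1)$ rounds and work per move.

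\subsection{Growing Clusters}
Fix a parameter $z$ with $b^4\le z\le 2^{o(b)}$, computable from $b$ in space $O(b)$ and polynomial time. The procedure \textsc{Grow} runs on a graph $Y$, which is either the cell network or the union of the tours of a forest. It partitions $Y$ into trees called \emph{clusters}, each either \emph{open} or \emph{frozen}. Initially all clusters are open singletons. A phase has three steps.
\begin{enumerate}
\item Each open cluster tosses a coin and writes the outcome on its nodes.
\item Each open cluster with tails searches for an edge to a node that has heads or is frozen. If it finds one, it joins that node's cluster through this edge.
\item Each open cluster with at least $z$ nodes becomes frozen.
\end{enumerate}
To perform step 3, a cluster moves a token along its tour, one slot per round, from one tick to the next. If the token completes the tour, the cluster has fewer than $z$ nodes. Otherwise the cluster has measured $b$, and has enough tape to compute $z$ and count its nodes. An open cluster never has more than $O(z^2)$ nodes, and frozen clusters do nothing. Hence a phase takes $z^{O(1)}$ rounds and $z^{O(1)}$ work per node.

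\begin{Claim}\label{c:grow}
W.h.p., after $O(\log n)$ phases, every component of $Y$ with fewer than $z$ nodes is a single open cluster, and every other component is partitioned into frozen clusters with at least $z$ nodes each. If $Y$ is a union of cycles, the clusters are paths with $O(z\log n)$ nodes.
\end{Claim}
\begin{proof}
An open cluster that is not a whole component joins another cluster with probability at least $1/4$. So the expected number of such clusters shrinks by a factor $3/4$ in every phase. On a cycle, a cluster has fewer than $3z$ nodes when it freezes, and it gains fewer than $2z$ in each later phase.
\end{proof}

\subsection{Simulating a Machine Network}
We run \textsc{Grow} on the cell network, and then on the tours of the resulting trees. The paths of slots so obtained are the \emph{base machines}. Every cell is assigned to the base machine that contains its first slot. Later we also run \textsc{Grow} on the tours of one more forest at a time, and call its frozen paths \emph{extra machines}.

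Two machines are adjacent in $K$ if they have slots in equal or adjacent cells. A cell contains $O(1)$ slots, so $M=O(m)$ and $\Delta=O(z\log n)$. The following claim is proved in Appendix~\ref{app:sim}.

\begin{Claim}\label{c:sim}
W.h.p.\ the cells can do the following.
\begin{enumerate}
\item In $Dz^{O(1)}$ rounds and $mz^{O(1)}$ work, build the base machines, with identifiers, a leader and a spanning tree of depth $D_K\le Dz^{O(1)}$.
\item Simulate the machine network, spending $z^{O(1)}$ rounds per round and $z^{O(1)}$ work per ring.
\item On the leader's instruction, and within the bounds of item 1, make every cell perform a local finite-state operation or read a specified bit of its weight. Within the same bounds, create or erase the extra machines of a given forest.
\end{enumerate}
\end{Claim}

\section{Mixing Terminals through Short Paths}\label{sec:mix}

\subsection{Prerequisites of the Mixing Procedure}
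Let $H$ be an overlay of polylogarithmic degree. We are given a set $A$ of nodes called \emph{terminals}, each belonging to one of at most $\lambda$ \emph{classes}. We are also given a hop bound $h\le2\lambda$ and a capacity $1\le U\le n^{O(1)}$.

A \emph{toll} $\pi=(w,y)$ consists of nonnegative numbers $w(v)$ on nodes and $y(a)$ on terminals. Its \emph{size}, and the \emph{cost} of a walk $P=(v_0,\dots,v_j)$ between terminals, are
\[
|\pi|=U\sum_v w(v)+\sum_a y(a),\qquad \pi(P)=y(v_0)+y(v_j)+\sum_{i=0}^{j}w(v_i).
\]
A \emph{node toll} is one with $y=0$. An \emph{embedded matching} consists of disjoint pairs of terminals, each pair within one class, together with paths that join them and have length at most $h$ and congestion $O(U\log n)$.

A \emph{basic operation} is a broadcast, a convergecast, a step of $H$, or a delivery of at most $|A|$ packets along walks in $H$ of length at most $h$ and congestion $U\lambda^{O(1)}$. We use two subroutines, both analyzed in Appendix~\ref{app:sub}.

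\begin{Claim}[\textsc{Match}]\label{c:match}
Let some terminals be red and some others blue, and let $\pi^0$ be a node toll. Call a walk \emph{eligible} if it has at most $h$ edges and leads from a red terminal to a blue terminal of the same class. W.h.p., using $\lambda^{O(1)}$ basic operations and $\lambda^{O(1)}$ bits per node, one can compute an embedded matching $\mu$ of red to blue terminals and a toll $\pi$ such that:
\begin{enumerate}
\item[(a)] every path $P$ of $\mu$ has $\pi^0(P)<2$;
\item[(b)] every eligible walk $P$ has $\pi^0(P)+\pi(P)\ge1$;
\item[(c)] $|\pi|=O(|\mu|\log n)$.
\end{enumerate}
\end{Claim}

Given matchings $\mu_1,\dots,\mu_t$, consider the random walk that starts at a terminal $a$ and goes through $\mu_t,\dots,\mu_1$ in this order. At each matching it crosses its incident edge, if there is one, with probability $1/2$. Let $p_a$ be the distribution of its last node. Appending a matching replaces $p_a$ and $p_{a'}$ by their average, for every matched pair. Call $a$ and $a'$ \emph{close} if
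\[
\sum_x\min\{p_a(x),p_{a'}(x)\}\ge 1/100,
\]
and \emph{far} otherwise. The vectors $p_a$ are never stored.

\begin{Claim}[\textsc{Color}]\label{c:color}
There is $\delta=\Omega(1/\log^2n)$ for which the terminals can be colored red, blue or neither, at random, so that:
\begin{enumerate}
\item[(a)] w.h.p.\ every red $a$ and blue $a'$ satisfy $\|p_a-p_{a'}\|_1\ge\delta$;
\item[(b)] for any fixed far pair, its first terminal is red and its second is blue with probability $\Omega(1)$.
\end{enumerate}
This takes one exchange along each of $\mu_1,\dots,\mu_t$, and $(t+1)\polylog n$ bits per terminal.
\end{Claim}

\subsection{Description of the Procedure}
The procedure \textsc{Mix} has a parameter $0<\varepsilon\le1$. It starts with no matchings and repeats the following iteration.
\begin{enumerate}
\item Draw $\Theta(\log n)$ independent colorings. For each, run \textsc{Match} with $\pi^0=0$. Let $\pi$ be the sum of the resulting tolls.
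\item If $|\pi|\le\varepsilon|A|$, stop and output $\pi$. Otherwise append the largest of the resulting matchings.
\end{enumerate}
Let $W$ be the graph on $A$ formed by the appended matchings.

\begin{Claim}\label{c:mix}
W.h.p.\ \textsc{Mix} stops with at most $T=O(\log^7n/\varepsilon)$ matchings, and the following hold.
\begin{enumerate}
\item[(a)] Two terminals of the same class are close if they are joined by a walk $P$ with at most $h$ edges and $\pi(P)<1$.
\item[(b)] Any list of close pairs in which each terminal appears at most $c$ times can be joined by paths in $W$ of length at most $2T$ and congestion $O(cT\log n)$.
\end{enumerate}
\end{Claim}
\begin{proof}
If an iteration does not stop, Claim~\ref{c:match}(c) shows that it appends a matching with $\Omega(\varepsilon|A|/\log^2n)$ pairs. Averaging two distributions $p,p'$ raises the sum of their entropies by
\[
\mathrm{KL}\big(p\,\big\|\,\tfrac{p+p'}2\big)+\mathrm{KL}\big(p'\,\big\|\,\tfrac{p+p'}2\big)\ge\tfrac14\|p-p'\|_1^2,
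\]
by Pinsker's inequality. For a matched pair this is at least $\delta^2/4$. The entropies of all the $p_a$ sum to at most $|A|\ln|A|$, which gives the bound on $T$.

In the last iteration, w.h.p.\ every far pair is colored red and blue by some coloring. Claim~\ref{c:match}(b) now gives (a).

For (b), let $a,a'$ be close. Choose $x$ with probability proportional to $\min\{p_a(x),p_{a'}(x)\}$. Run the random walks from $a$ and from $a'$, each conditioned on ending at $x$, and concatenate them. Each trajectory from $a$ or $a'$ is used with at most $100$ times its unconditioned probability. The transition matrices are doubly stochastic, so the expected number of visits to a node, over the entire list, is at most $100c(T+1)$. Make these choices independently for the pairs, erase loops, and apply Chernoff's bound.
\end{proof}

The paths in (b) are used only in the analysis. When $1/\varepsilon$ is polylogarithmic, \textsc{Mix} uses $\lambda^{O(1)}$ basic operations and $\lambda^{O(1)}$ bits per node.

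\section{Performing Routing with Small Memory}\label{sec:route}

\subsection{Reducing the Degree}

\begin{Claim}\label{c:degree}
W.h.p., in $O^*(D_K+1)$ rounds, with $O^*(M)$ work and $\sqrt\Delta\polylog n$ bits per machine, one can build an overlay $H_0$ of maximum degree three with the following properties.
\begin{enumerate}
\item Each machine hosts $\sqrt\Delta\polylog n$ nodes. Two of them are its \emph{representatives}.
\item The routes have length at most two and congestion $O(\Delta)$.
\item If pairs of machines can be joined in $K$ by walks of length and congestion at most $q$, then their representatives can be joined in $H_0$ by walks of length and congestion $O^*(q)$.
\end{enumerate}
\end{Claim}
\begin{proof}
Put $\tau=\lceil\sqrt\Delta\rceil$. Initially all edges are \emph{live}. Each edge is eventually \emph{kept} by one of its ends, or \emph{dropped}. Consider a stage that begins with $E$ live edges.

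Every machine with at most $\tau$ live edges keeps them, and they cease to be live. Let $A$ be the set of the other machines, so that $|A|\le2E/\tau$. Run \textsc{Mix} on the remaining live edges, with terminal set $A$, one class, $h=U=1$ and $\varepsilon=\tau/(4\Delta)$.

In place of \textsc{Match}, compute a maximal matching of the red--blue live edges, and put $w=0$ and $y=1$ on the matched terminals. The algorithm of Israeli and Itai \cite{II} finds a maximal matching in $O(\log n)$ rounds w.h.p., and a machine needs to store only $O(1)$ identifiers for it. This satisfies items (b) and (c) of Claim~\ref{c:match}, so Claim~\ref{c:mix} applies, with $T=\sqrt\Delta\polylog n$.

Keep the edges of $W$. The final toll is integral, so its support $X$ has at most $\varepsilon|A|$ machines. Drop every other live edge that has no end in $X$. Its ends are close by Claim~\ref{c:mix}(a). The edges that touch $X$ remain live, and there are at most $\Delta\varepsilon|A|\le E/2$ of them. Thus $O(\log n)$ stages suffice.

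Whether an edge is live can be deduced from the membership of its ends in the earlier sets $A$ and $X$. A machine therefore stores only these $O(\log n)$ bits, the $O((\tau+T)\log n)$ edges that it keeps, and the data of \textsc{Color}. By Claim~\ref{c:mix}(b), with $c=\Delta$, all dropped edges can be replaced by paths of kept edges with length and congestion $O^*(1)$.

For each machine $v$, the overlay $H_0$ contains a path that consists of its two representatives and one node $(v,e)$ for each kept edge $e$ at $v$. For a kept edge $e=uv$, the nodes $(u,e)$ and $(v,e)$ are adjacent, and both are hosted by the machine that keeps $e$. The edges of the path of $v$ are routed through $v$. To set them up, $v$ scans its neighbors in order of identifier, and announces one consecutive pair per round. A walk of kept edges is followed in $H_0$ by moving along these paths, which have at most $\Delta+2$ nodes. The three properties follow.
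\end{proof}

\subsection{Shortening Walks}

\begin{Claim}\label{c:short}
There is $\kappa=\polylog n$ with the following property. Over any overlay $H$ of maximum degree three, one can build an overlay $H'$ of maximum degree three that contains the nodes of $H$, such that w.h.p.:
\begin{enumerate}
\item each node of $H$ gives rise to at most $\kappa$ nodes of $H'$, on the same host;
\item the edges of $H'$ are walks in $H$ of length at most $2\lambda$ and congestion at most $\kappa$;
\item if a family of $n^{O(1)}$ walks in $H$, fixed in advance, has length at most $\ell$, where $\ell\ge\lambda$, and congestion at most $c$, then their ends can be joined in $H'$ by walks of length at most $\kappa\ell/\lambda$ and congestion at most $\kappa c$.
\end{enumerate}
The construction uses $\lambda^{O(1)}$ basic operations with $U=1$, and $\lambda^{O(1)}$ bits per node.
\end{Claim}
\begin{proof}
We use one class and $U=1$. We turn every toll into a node toll by adding $y$ to $w$. This preserves its size, and does not lower the cost of a walk with distinct ends.

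Let $\Gamma$ be a large constant times $\log n$. To \emph{round} a toll $\pi$, put each node $v$ into a set $X$ independently with probability $\min\{1,\Gamma w(v)\}$, and repeat until $|X|\le2\Gamma|\pi|$. By Markov's inequality an attempt succeeds with probability at least $1/2$. Hence a fixed path of cost at least $1/8$ avoids $X$ with probability at most $2e^{-\Gamma/8}$. The closed neighborhood $N[X]$ in $H$ has at most $8\Gamma|\pi|$ nodes.

\emph{Construction.} We add edges to $H$, obtaining a graph $H^+$. Let $A_0=V(H)$. For $j=0,1,\dots$, as long as $A_j\ne\emptyset$, do the following.
\begin{enumerate}
\item Run \textsc{Mix} on $A_j$ with $h=2\lambda$ and $\varepsilon=1/(32\Gamma)$. Add its matchings to $H^+$. Round its toll $\pi_j$ to a set $X$. Put $A_{j+1}=X$ and $B=N[X]\setminus A_j$.
\item While $B\neq\emptyset$, run \textsc{Match} with red set $B$, blue set $A_j$, $h=\lambda$ and $\pi^0=4\pi_j$, obtaining $\mu$ and $\pi$.
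\begin{enumerate}
\item If $|\pi|>|B|/(16\Gamma)$, add $\mu$ to $H^+$ and remove the matched nodes from $B$.
\item Otherwise round $\pi$ to a set $X$, add $X$ to $A_{j+1}$, and replace $B$ by $N[X]\setminus A_j$.
\end{enumerate}
\end{enumerate}
In case (a), the set $B$ loses an $\Omega(1/\log^2n)$ fraction of its nodes. In case (b), $|N[X]|\le|B|/2$. So the loop has $O(\log^3n)$ iterations. The first set $N[X]$ has at most $|A_j|/4$ nodes, and each later one is at most half as large as its predecessor. Therefore $|A_{j+1}|\le|A_j|/2$, and there are $O(\log n)$ levels $j$.

Altogether we add polylogarithmically many embedded matchings. To obtain $H'$, replace each node of $H^+$ by a path that consists of the node itself and one new node for each incident edge. This gives items 1 and 2. It lengthens walks only by a polylogarithmic factor, so it suffices to prove item 3 for $H^+$.

\emph{Rerouting.} Erase loops from the given walks, and cut each into at most $2\ell/\lambda$ \emph{pieces} with at most $\lambda$ edges. W.h.p., every subpath of a piece that avoids $A_{j+1}$ costs less than $1/8$ under each toll rounded at level $j$. Let $P$ be such a subpath, leading from $u\in A_j$ to a node $x$. We make two observations.
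\begin{enumerate}
\item[(i)] If $x\in A_j$, then $u$ and $x$ are close at level $j$, by Claim~\ref{c:mix}(a).
\item[(ii)] If $x\in N[A_{j+1}]\setminus A_j$, then $x$ has a neighbor $u'\in A_j$ in $H^+$ that is close to $u$ at level $j$.
\end{enumerate}
To see (ii), note that $x$ belonged to $B$ at some time. While it did, case (b) could not occur: the reverse of $P$ would be eligible with $4\pi_j(P)+\pi(P)<5/8$, contradicting Claim~\ref{c:match}(b). So $x$ was matched to some $u'\in A_j$. By Claim~\ref{c:match}(a), the matching path has $\pi_j$-cost less than $1/2$. Together with $P$ it forms a walk from $u$ to $u'$ with at most $2\lambda$ edges and $\pi_j$-cost less than one. Hence $u$ and $u'$ are close.

Now let $P_0$ be a piece. If $P_j$ meets $A_{j+1}$, let $P_{j+1}$ be its subpath from its first to its last node in $A_{j+1}$. Both ends of $P_j$ lie in $A_j$. The ends of the last path $P_j$ are close by (i).

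For an earlier $j$, let $u$ be an end of $P_j$ that differs from the corresponding end $u^+$ of $P_{j+1}$. Let $x$ be the node just before $u^+$ on the way from $u$. By (i) or (ii), we can get from $u$ to $x$ using one close pair and at most one edge of $H^+$. One edge of $H$ then leads to $u^+$.

Thus each piece is replaced by $O(\log n)$ close pairs and single edges. All their ends are within distance one of the piece in $H^+$, which has polylogarithmic degree. So every node takes part in $c\polylog n$ of them. Applying Claim~\ref{c:mix}(b) at each level replaces every piece by a walk of polylogarithmic length, with total congestion $c\polylog n$.
\end{proof}

\subsection{Exchanging Messages between Pairs}

\begin{Claim}\label{c:route}
Let $k\ge1$ ordered pairs of distinct machines be given, such that no two pairs have the same first member or the same second member. Suppose that both members of a pair know both identifiers. Let $q$ be the least number such that the pairs can be joined by walks in $K$ of length and congestion at most $q$. Then, without knowing $q$, all pairs can exchange messages of polylogarithmic size in $O^*(D_K+q)$ rounds, with $O^*(M+kq)$ work and $\sqrt\Delta\,\lambda^{O(1)}$ bits per machine, w.h.p.
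\end{Claim}
\begin{proof}
The leader tries the guesses $1,2,4,\dots$ for $q$ until a convergecast shows that all pairs have succeeded. The resource bounds below hold for any guess, whether or not suitable walks exist. So we may assume that $q$ is known.

\emph{Shortening.} Build $H_0$ by Claim~\ref{c:degree}, and give each pair two representatives of its own, called its terminals. The terminals of the pairs can be joined in $H_0$ by walks of length and congestion at most $\ell_0=O^*(q)$, where we take $\ell_0>\lambda$. Build $H_{i+1}$ over $H_i$ by Claim~\ref{c:short}. Stop at the first $I$ with $\ell_0(\kappa/\lambda)^I\le\lambda$. Then $I=O(\log n/\log\lambda)$, and $\lambda^I<\ell_0\kappa^{I-1}$ by the minimality of $I$. Equation~\eqref{eq:lambda} gives the following.
\begin{itemize}
\item The routes of each $H_i$ have length at most $2(2\lambda)^I=O^*(q)$ and congestion $O^*(1)$.
\item Each machine hosts $\sqrt\Delta\,\lambda^{O(1)}$ nodes.
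\item In $H_I$ the pairs can be joined by walks of length at most $\lambda$ and congestion at most some known $U_0=O^*(q)$.
\end{itemize}
Walks of congestion $O^*(1)$ in $K$ have total length $O^*(M)$. So, by Claim~\ref{c:deliver}, each step of $H_i$ and each basic operation used so far takes $O^*(D_K+q)$ rounds and $O^*(M+q)$ work.

\emph{Separating the pairs.} The \emph{key} of a pair is the concatenation of its two identifiers. Write it with $J=O(\log n/\log\lambda)$ digits in base $\lambda$. Put $W_0=H_I$. For $i=0,\dots,J-1$, run \textsc{Mix} on $W_i$ with $\varepsilon=1/(4J)$ and the $2k$ terminals, where the class of a terminal is digit $i+1$ of its key. Let $W_{i+1}$ be the resulting overlay. For $i=0$ use $h=\lambda$ and $U=U_0$. For $i>0$ use $h=2T$ and $U=O(T\log n)$, the bounds of Claim~\ref{c:mix}(b) for $c=1$.

By induction, adjacent terminals of $W_i$ agree on the first $i$ digits. So an edge of $W_J$ can only join the two terminals of one pair.

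We claim that at least half of the pairs are adjacent in $W_J$. Initially all pairs \emph{survive}. Suppose that the surviving pairs are joined in $W_i$ by walks of length at most $h$ and congestion at most $U$, and let $\pi$ be the toll computed on $W_i$. Each terminal is an end of at most one walk, so the walks have total cost at most $|\pi|\le k/(2J)$. Discard the at most $k/(2J)$ pairs whose walks cost at least one. The others are close, so Claim~\ref{c:mix}(b) provides the required walks in $W_{i+1}$. After $J$ levels at least $k/2$ pairs survive. They are connected in $W_J$, and hence adjacent. One step of $W_J$ delivers their messages. We repeat with the remaining pairs, $O(\log n)$ times.

The routes of $W_1$ have length and congestion $O^*(q)$. Each further level multiplies both by $\polylog n$, so by \eqref{eq:lambda} they remain $O^*(q)$. Apart from steps of $H_I$, broadcasts and convergecasts, every basic operation thus delivers $k\polylog n$ packets on walks in $K$ of length and congestion $O^*(q)$. This takes $O^*(D_K+q)$ rounds and $O^*(M+kq)$ work. There are $\lambda^{O(1)}$ such operations.

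Finally, each overlay node stores $\lambda^{O(1)}$ bits. A packet, with its stack of at most $I+J+2$ short walks, also has $\lambda^{O(1)}$ bits, and a machine holds only $O(\log n)$ packets in transit.
\end{proof}

\section{Constructing MST via Forest Aggregation}\label{sec:mst}

Our first algorithm uses Claim~\ref{c:route}, which needs at most $\sqrt\Delta\,\lambda^{c}$ bits for an absolute constant $c$. Since $\Delta=O(z\log n)$, the choice $z=\lambda^{2c+2}$ makes this fit in a machine. Then $O^*(\cdot)$ hides a factor $\lambda^{O(1)}$. Our second algorithm uses $z=b^4$.

\subsection{Aggregating over a Forest}

\begin{Claim}\label{c:agg}
Let a forest $F\subseteq G$ be marked, and let every cell hold a monoid element. W.h.p., every cell can learn the sum over the cells of all vertices in its tree of $F$:
\begin{enumerate}
\item in $\SQ\cdot\lambda^{O(1)}$ rounds and $m\lambda^{O(1)}$ work, with the first choice of $z$;
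\item in $\tilde O(D+\sqrt n)$ rounds and $\tilde O(m)$ work, with the second.
\end{enumerate}
\end{Claim}
\begin{proof}
Each vertex sums its values into cell $0$ along its binary tree, and at the end sends the answer back down. Let $F_0$ consist of the edges of $F$ and the paths in these binary trees from their ports to cell $0$. This is a forest with $O(n\log n)$ cells. Put the value of each vertex into one slot of its cell $0$. A vertex that is isolated in $F$ is already done.

Run \textsc{Grow} on the tours of $F_0$. A tour with fewer than $z$ slots becomes one cluster, which sums its values directly. The other tours become cycles of extra machines. Let $M_F=O(n\log n)$ be the number of these machines. Each sums the values in its own slots.

\emph{Contracting the cycles.} Let $S_0$ be the set of extra machines, and let $S_{j+1}$ contain each member of $S_j$ independently with probability $1/2$. At level $j$, each member of $S_j$ on an unfinished cycle knows the previous and the next member. It also holds the sum of the values from itself up to, but excluding, the next member. A cycle with one machine is finished at once.

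Let $r$ be a large constant times $\log n$. In $r$ exchanges between consecutive members, each member learns the data of the $r$ members on either side, including whether they belong to $S_{j+1}$. If a cycle has at most $r$ members, they all learn its total, and it is finished. Otherwise, w.h.p.\ every $r$ consecutive members include one from $S_{j+1}$, so the members of $S_{j+1}$ can compute their data for the next level. All cycles finish within $O(\log n)$ levels. The totals are then passed back through the levels in reverse order, using the same exchanges.

W.h.p., for every $j$, we have $|S_j|=O(M_F/2^j+\log n)$, and consecutive members of $S_j$ are at most $g_j=O(\min\{2^j\log n,M_F\})$ apart on their cycle. Hence $|S_j|\,g_j=\tilde O(M)$. It remains to implement one exchange.

\emph{First algorithm.} Apply Claim~\ref{c:route} to the pairs of consecutive members. The cycles themselves show that $q=O(g_j)$, so the work is $O^*(M)$. We show that also $q=O^*(\SQ)$.

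The parts of the tours between the first slots of consecutive members project to walks in $F$ with edge congestion at most two. Replace them by the walks in $G$ given by Claim~\ref{c:forest}. To follow these in the cell network we must connect pairs of cells inside vertices, and each cell appears in $O(\SQ)$ such pairs.

Connect both cells of a pair to a common uniformly random cell of their vertex, by shifting in its bits one at a time, as in Valiant's routing scheme. After $i$ shifts a walk is uniform over $2^i$ cells, and each cell can be reached from $2^i$ starting cells. So the expected load on a cell is $O(\SQ)$ per shift. By Chernoff's bound there are connections of length $O(\log n)$ and congestion $O(\SQ\log n)$.

Replace every cell by its base machine. This gives walks in $K$ of length and congestion $O^*(\SQ)$. Since $D\le\SQ$, Claims~\ref{c:sim} and~\ref{c:route} give item 1.

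\emph{Second algorithm.} Let $L=\max\{D_K,\sqrt{M_F}\}=\tilde O(D+\sqrt n)$. If $2^j\le L$, send the messages along the cycles. By Claim~\ref{c:deliver} this takes $\tilde O(L)$ rounds and $\tilde O(M)$ work.

If $2^j>L$, there are $k=O(M_F/L+\log n)$ messages, and we send them through the spanning tree of $K$. For this we use preorder numbers as addresses, and each machine stores the interval of numbers in its subtree. These are computed by a convergecast and a broadcast, in which a parent serves one child per round. A machine finds the next hop by scanning the intervals of its children. The walks have length $O(D_K)$ and congestion $O(k)$. So the exchange takes $O(D_K+k)=\tilde O(L)$ rounds and $O(M+k(k+D_K))=\tilde O(M)$ work. A machine uses $O(\log^3n)$ bits, which is less than $z$. Claim~\ref{c:sim} gives item 2.
\end{proof}

\subsection{Carrying out a Single Phase}
We maintain a forest $F$, initially without edges, whose trees are called \emph{fragments}. Claim~\ref{c:agg} lets every fragment compute the OR of one bit per cell. As in \cite{EGH}, this suffices for a Bor\r{u}vka phase.

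To \emph{elect} one of several candidate cells, a fragment repeats the following $O(\log n)$ times. Each candidate tosses a bit, and if the OR is one, the candidates that tossed zero withdraw. W.h.p.\ exactly one remains. A phase has four steps.
\begin{enumerate}
\item Each fragment elects a cell, which announces $O(\log n)$ random bits, one at a time. A port becomes a candidate if it ever receives a different bit from the one received by the opposite port. W.h.p.\ the candidates are exactly the ports of outgoing edges.
\item The candidates compare their weights, starting with the most significant bit. Whenever some candidate in the fragment has a zero, those with a one withdraw.
\item Each fragment elects one of its remaining candidates.
\item Each fragment tosses a coin. If it has tails and its elected edge leads to a fragment with heads, the edge is added to $F$.
\end{enumerate}

\begin{Claim}\label{c:phase}
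A phase uses $O(\log n)$ forest aggregations and instructions. W.h.p., after $O(\log n)$ phases $F$ is an MST.
\end{Claim}
\begin{proof}
Add the chosen edges one at a time. No chosen edge touches a fragment with tails, except that fragment's own edge. So each edge, when added, is a lightest edge leaving a component of the current forest. By the cut property, $F$ remains contained in some MST, even when weights are tied. A fragment with an outgoing edge joins another with probability $1/4$, so the expected number of such fragments shrinks by a factor $3/4$ per phase.
\end{proof}

\subsection{Using the Algorithm to Solve Partwise Aggregation}
For the MSF problem, only ports of the marked subgraph become candidates. For PWA, we compute a spanning forest of the parts in this way, omitting step 2, and then apply Claim~\ref{c:agg} once more.

\begin{Remark}\label{rem:words}
The same algorithm aggregates $O(\log n)$-bit values under any commutative and associative operation that the vertices can evaluate, using $O(\log n)$ bits per port and per message. Each cell receives $O(1)$ registers for values, and a machine evaluates the operation by passing the operands to one of its cells.
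\end{Remark}

\subsection{Analysis of Complexity}
The algorithm performs the setup of Claim~\ref{c:sim}, followed by $O(\log^2n)$ forest aggregations and instructions. Every cell is a finite automaton, a vertex $v$ simulates fewer than $2\deg v$ cells, and the number of messages is at most the work of the cells. Claims~\ref{c:agg} and~\ref{c:phase} therefore yield our main result.

\begin{theorem}\label{thm:main}
There are two randomized algorithms for anonymous networks of unknown topology that use $O(1)$ bits of memory per port and $O(1)$-bit messages, and solve the MST, MSF and PWA problems w.h.p.\ on every connected network $G$.
\begin{enumerate}
\item The first takes $\SQ(G)\cdot2^{O(\sqrt{\log n\log\log n})}$ rounds and sends $m\cdot2^{O(\sqrt{\log n\log\log n})}$ messages.
\item The second takes $\tilde O(D+\sqrt n)$ rounds and sends $\tilde O(m)$ messages.
\end{enumerate}
\end{theorem}

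\appendix

\section{Analysis of the Simulation}\label{app:sim}
This appendix proves Claim~\ref{c:sim}. We use repeatedly that a machine has between $z$ and $O(z\log n)$ slots, and that a token which waits for a neighbor or a tick causes no work.

\subsection{Building the Base Machines}
The first two executions of \textsc{Grow} have no global control, so we synchronize them locally, as in Awerbuch's synchronizer $\alpha$. Every node records, modulo three, the number of steps that it has finished. Before a step, the root of an open cluster tours the cluster. At each node it waits until all neighbors have finished the previous step or are frozen. An edge chosen in step 2 enters the tour of an absorbing open cluster when that cluster's root reaches it before step 3. A cluster that joined a frozen one marks itself frozen in step 3. By induction, all clusters complete $i$ phases within $iz^{O(1)}$ rounds.

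In these two executions every component has at least $z$ nodes. So they end by themselves, with all nodes frozen, and phases need not be counted. A slot joins the second execution once all cells within distance two are frozen, since its neighbors on the tour are then final. Until then these neighbors wait for it. Similarly, a frozen path is final once the slots next to its two ends are frozen. Its first slot, the \emph{front}, then starts the machine. The machine measures $b$ and draws a random $O(\log n)$-bit identifier. W.h.p.\ the identifiers are distinct.

\subsection{Reading a State}
A machine runs two independent heads, a \emph{client} and a \emph{server}. To read a neighbor, the client goes to a slot where the two machines touch, raises a flag, and waits. The flag sends a signal to the neighbor's front, which starts its server, or schedules one more sweep if the server is busy. The server sweeps its tape. For each flag that it finds, it transmits its state bit by bit, with acknowledgments. A machine's update of its own state is handled as one more request to its server, so reads are atomic.

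A client has only one open request, and a server waits only for the client that it is serving. Hence there is no deadlock. A sweep serves $O(z\log n)$ requests, so a read takes $z^{O(1)}$ rounds and work. Repeated contacts with the same neighbor are recognized by its identifier.

A machine can also emit a \emph{pulse}, which runs along its path from the front. At every contact with another machine a copy branches off and runs to that machine's front. Copies that meet merge.

\subsection{Electing the Leader}
Each machine draws a \emph{level}, the number of heads before the first tails in a sequence of coin tosses. Its \emph{rank} is the pair (level, identifier). W.h.p.\ all levels are $O(\log n)$, and at most $c\log n$ machines have the top level, for a suitable constant $c$.

Each machine initially holds its own rank. When it sees a higher rank at a neighbor, it adopts that rank and takes the neighbor as its parent, unless it has already adopted $c\log n$ ranks of that level. It \emph{reports} a rank when it has seen that all its neighbors hold this rank and that all its children have reported it. A machine emits a pulse whenever its state changes, and rescans its neighbors whenever it receives one. A machine that reports its own rank becomes the leader.

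If a machine reports its own rank, then the machines that reported this rank form a set closed under taking neighbors. So all machines have held this rank, and it is the highest. Conversely, the highest rank is never refused, so it reaches every machine in $Dz^{O(1)}$ rounds. This also bounds the depth of its tree, and the reports return in $Dz^{O(1)}$ further rounds. Each machine changes its state $O(\log^2n)$ times, so the work is $mz^{O(1)}$. The leader then waits $z^{O(1)}$ rounds for the last scans to end. This proves item 1.

\subsection{Keeping Time}
A round of the machine network is simulated by a \emph{frame} of $R=z^{O(1)}$ ticks, where $R$ is a sufficiently large power of two. Reading and computing take place in the second quarter of a frame, and states are overwritten in the third. An awake machine counts ticks modulo $R$. The counter has $o(b)$ bits, so a separate head can update it between two ticks. A sleeping machine leaves its counter at zero. The leader begins the first frame at a tick of its choice.

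A machine that rings stays awake, and emits two pulses at the start of the next frame. The \emph{fast} pulse advances one slot per tick, and the \emph{slow} pulse one slot per two ticks. Both disappear during the first quarter.

Consider a sleeping machine with ringing neighbors. Let $\ell$ be the length of the shortest pulse route from the front of any of them to its own front. The first fast pulse arrives at tick $\ell$ of the frame, and the first slow pulse at tick $2\ell$. Between these two arrivals the machine adds two to its counter at every tick, and afterwards it adds one. From tick $2\ell$ on, its counter is therefore correct.

By induction, all awake machines agree on the frames. A ring wakes at most $\Delta+1$ machines for one frame, so it costs $z^{O(1)}$ work. This proves item 2.

\subsection{Instructions}
The leader broadcasts an instruction, and each base machine passes it to its cells in one sweep. Different cells may act in different frames. To make this harmless, a local operation first writes its result to a spare register, and a second instruction commits it.

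To make a cell read bit $i$ of its weight, its machine places a token on its path, $i$ slots away from that cell. This is possible in one of the two directions because $z\ge2b$. The token leaves at a tick and moves one slot per round, so it reaches the cell just when bit $i$ is presented.

To create extra machines, the leader issues the steps of $O(\log n)$ phases of \textsc{Grow} as instructions, and waits $z^{O(1)}$ rounds after each. The frozen paths then initialize themselves as before, but ignore pulses. Each is switched on by the base machine of its front cell, in the last quarter of a frame, when no pulse is moving. It becomes a child of that machine in the spanning tree. Extra machines are erased by another instruction. This proves item 3. \qed

\section{Analysis of the Subroutines of \textsc{Mix}}\label{app:sub}

\subsection{The Matching Subroutine}
We prove Claim~\ref{c:match} by packing walks fractionally with exponential prices, in the style of Young \cite{Young}, and then rounding.

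\subsubsection{The Fractional Packing}
There is a \emph{resource} of capacity $U$ for every node, and a further resource of capacity one for every red or blue terminal. An eligible walk uses a node's resource once per visit, and uses the terminal resources of its two ends. Let $\alpha_r(P)$ be the number of uses of $r$ by $P$, divided by the capacity of $r$.

Let $\nu=n^{O(1)}$ be a power of two that exceeds $U$, $2h+4$ and the number of resources. Put $\Lambda=2\log_2\nu+2$. Given weights $f(P)\ge0$ on the eligible walks, define loads and prices by
\[
\ell_r=\sum_P\alpha_r(P)f(P),\qquad x_r=2^{\lfloor\ell_r\rfloor}/\nu .
\]
The prices define a toll $\pi$, with $w(v)=x_v/U$ for nodes and $y(a)=x_a$ for terminals. Thus $|\pi|=\sum_rx_r$ and $\pi(P)=\sum_r\alpha_r(P)x_r$.

The quantity $\pi^0(P)+\pi(P)$ is a sum of at most $2h+4$ terms. Round each term down to a multiple of $1/(2h+4)$, and call $P$ \emph{cheap} if the rounded sum is less than one. A cheap walk has $\pi^0(P)+\pi(P)<2$. Every other eligible walk has $\pi^0(P)+\pi(P)\ge1$.

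When all loads are below one, the terms of $\pi$ round to zero. If no walk is cheap at this point, return the empty matching and the zero toll. Otherwise give every cheap walk the same weight $f_0=n^{-O(h)}$, small enough that all loads stay below one. Then, as long as a cheap walk exists, multiply the weights of all cheap walks by $1+1/\Lambda$ and update the prices. Prices only increase, so a walk that is not cheap never becomes cheap.

A resource on a cheap walk has $x_r<2U$, and hence $\ell_r<\Lambda-1$. So an iteration raises each load by less than one, and all loads stay at most $\Lambda$. Since $f(P)$ is at most the load of its first terminal, there are $O(\Lambda\log(\Lambda/f_0))=O(h\log^2n)$ iterations. At the end no walk is cheap, which gives (b).

Let $\Phi=\sum_r2^{\ell_r}/\nu$ and $\|f\|=\sum_Pf(P)$. Initially $\Phi\le2$. Mark the increments of one iteration by primes. Since $2^t\le1+t$ for $0\le t\le1$,
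\[
\Phi'\le2\sum_rx_r\ell'_r=2\sum_Pf'(P)\,\pi(P)\le4\|f'\|.
\]
Therefore the final toll satisfies $|\pi|\le\Phi\le2+4\|f\|$.

\subsubsection{Rounding}
Each red terminal independently sends at most one token, choosing each walk $P$ that starts there with probability $f(P)/(2\Lambda)$. Each blue terminal that receives tokens accepts one, and the loops of its walk are erased. The accepted tokens return along their paths to inform the red terminals. Item (a) holds because only walks that were once cheap have positive weight.

The expected number of visits to a node is at most $U/2$. So w.h.p.\ a node is visited by $O(U+\log n)$ distinct tokens, and $O(U+h\log n)$ times in total. Likewise a blue terminal receives $O(\log n)$ tokens.

A blue terminal $a$ expects $\ell_a/(2\Lambda)\le1/2$ tokens, so it is matched with probability at least $\ell_a/(4\Lambda)$. The expected size $\sigma$ of the matching is thus at least $\|f\|/(4\Lambda)$. The events that two different blue terminals are matched are negatively correlated, so the variance is at most $\sigma$. If $\sigma\ge8$, Chebyshev's inequality gives size at least $\sigma/2$ with probability at least $1/2$. If $\sigma<8$, then $|\pi|=O(\Lambda)$ and a single pair suffices for (c).

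We therefore make $O(\log n)$ trials, and one more in which a single red terminal of positive load sends a token with certainty. The largest matching found satisfies (c) w.h.p.

\subsubsection{Analysis of Complexity}
The walks are never listed. In each iteration, for every class, number of edges and rounded cost less than one, a node counts the walks that reach it from red terminals and the walks that lead from it to blue terminals. These tables are filled in $O(h)$ steps of $H$, by increasing number of edges. Sums of products of their entries give the number of uses of each resource by cheap walks. All cheap walks have the same weight, so each node can update its loads.

The weight $f$ is a sum, over the initialization and the iterations, of a constant times the indicator of the walks then cheap. A token first chooses one of these terms, with the appropriate probability. It then samples a uniform cheap walk from its terminal, one edge at a time, with probabilities proportional to the numbers of completions. For this each node keeps its own tables and those of its neighbors, from all iterations. These are $\lambda^{O(1)}$ numbers of $\lambda^{O(1)}$ bits each. \qed

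\subsection{The Coloring Subroutine}
We prove Claim~\ref{c:color} using signs of Cauchy projections \cite{LSH}. Recall that if $g$ has independent standard Cauchy coordinates, then $\langle g,p\rangle$ is distributed as $\|p\|_1$ times a standard Cauchy variable $\xi$. For $t>0$ we have $\Pr[|\xi|\le t]\le t$ and $\Pr[|\xi|\ge t]\le2/(\pi t)$, and $\Pr[\xi\ge1]=1/4$.

Let $c_1\gg c_2\gg1$ be constants, and put $r=\lceil c_1\log^2n\rceil$ and $\delta=(4c_2\log n)^{-2}$. Draw $r$ independent Cauchy vectors $g^1,\dots,g^r$ indexed by $A$, where each terminal draws its own coordinates. Averaging along $\mu_1,\dots,\mu_t$ in this order gives $\langle g^i,p_a\rangle$ to terminal $a$. Let $s_i(a)$ be its sign, and let $Z_a=\sum_is_i(a)$. Color $a$ red if $Z_a\ge\sqrt r$, and blue if $Z_a\le-\sqrt r$.

W.h.p.\ all coordinates and projections have absolute values between $n^{-O(1)}$ and $n^{O(1)}$. So truncating the coordinates to $O(\log n)$ bits changes no sign. Each averaging adds one bit, which gives the memory bound.

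Fix $a$ and $a'$. Let $I$ be the set of indices where their signs differ. Each index lies in $I$ independently, with the same probability $\phi$. Write
\[
Z_a=X+Y,\qquad Z_{a'}=X-Y,\qquad\text{where } Y=\sum_{i\in I}s_i(a).
\]
Negating $g^i$ flips both signs and preserves $I$. Hence, given $I$, the variables $X$ and $Y$ are independent sums of independent uniform signs.

Suppose that $d=\|p_a-p_{a'}\|_1<\delta$. The signs can differ only if $|\langle g,p_a\rangle|\le\sqrt d$ or $|\langle g,p_a-p_{a'}\rangle|\ge\sqrt d$. So $\phi\le2\sqrt d\le1/(2c_2\log n)$, and w.h.p.\ $|I|\le r/(c_2\log n)$. Opposite colors require $|Y|\ge\sqrt r$. By Hoeffding's inequality this has probability at most $2e^{-(c_2\log n)/2}$. This proves (a).

Suppose instead that $a$ and $a'$ are far, and let $o$ be the pointwise minimum of $p_a$ and $p_{a'}$. The vectors $p_a-o$ and $p_{a'}-o$ have disjoint supports and mass at least $0.99$. With probability at least $1/16$, their projections are at least $0.99$ and at most $-0.99$, respectively. Also $|\langle g,o\rangle|\ge0.99$ has probability less than $1/100$. Hence $\phi\ge1/20$, and w.h.p.\ $|I|\ge r/40$.

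Given such an $I$, the central limit theorem gives $Y\ge3\sqrt r$ with probability $\Omega(1)$. Chebyshev's inequality gives $|X|\le2\sqrt r$ with probability at least $3/4$. When both events occur, $a$ is red and $a'$ is blue. This proves (b). \qed

\end{document}
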